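\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[margin=1.3in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\MM}{\mathrm{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\ul}[1]{\underline{\smash{#1}}}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Sper}{Sper}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cof}{cofib}
\DeclareMathOperator{\vcd}{vcd}

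\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title[The stable Galois correspondence for arbitrary fields]{The stable Galois correspondence\\ for arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Galois extension $L/k$ with group $G$ gives a functor $c^*_{L/k}:\SH^G\to\SH_k$ from equivariant to motivic spectra. Heller and Ormsby proved that it is full and faithful when $k$ is real closed and $L=k[i]$. We find all extensions, finite or infinite and in any characteristic, with this property: they are the extensions $k[i]/k$ of characteristic zero for which $k[i]$ is solvably closed. We also determine when the functor is full and when it is faithful. For a field of characteristic zero and virtual cohomological dimension $d$, we identify the weight zero motivic stable stems in degrees at least $d-2$ with equivariant stable cohomotopy groups of the absolute Galois group. This comparison is integral and its range is sharp. For $d\le 3$ it recovers the category of Artin motivic spectra from the Galois group alone.
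\end{abstract}

\maketitle

\section{Introduction}
By a theorem of Levine \cite{Levine}, classical stable homotopy theory embeds in the stable motivic homotopy theory of any algebraically closed field of characteristic zero. Heller and Ormsby \cite{HO1} lifted the Galois correspondence of a finite Galois extension $L/k$ with group $G$ to a functor $c^*_{L/k}:\SH^G\to\SH_k$. In \cite{HO2} they proved that it is full and faithful when $k$ is real closed and $L=k[i]$.

Necessary conditions come from the Dress map $A(G)\to GW(k)$, which is the effect of $c^*_{L/k}$ on endomorphisms of the unit. It is bijective exactly when $L=k$ is quadratically closed, or $k$ is euclidean and $L=k[i]$ \cite[\S3]{HO1}. Rojas-Echenique \cite{Rojas} determined when it is injective and when it is surjective. These results leave a gap between real closed and euclidean fields, and between algebraically and quadratically closed fields. Heller and Ormsby also ask what happens for infinite extensions \cite[\S1.4]{HO1}. Our first theorem settles all cases. A field is \emph{solvably closed} if it has no nontrivial abelian extension. We write $k[i]$ for $k(\sqrt{-1})$, which may equal $k$.

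\begin{theorem}\label{thm:main}
Let $L/k$ be a Galois extension, finite or infinite, of fields of any characteristic, with Galois group $G$. The following are equivalent.
\begin{enumerate}[(i)]
\item The functor $c^*_{L/k}:\SH^G\to\SH_k$ is full and faithful.
\item Its restriction to compact objects is full.
\item The characteristic is zero, $L=k[i]$, and $L$ is solvably closed.
\end{enumerate}
Moreover, $c^*_{L/k}$ is faithful if and only if the characteristic is zero and either $L=k$, or $L=k[\sqrt a]$ for an element $a\in k$ which is not a sum of squares.
\end{theorem}

For example, let $\Q^{\mathrm{solv}}\subset\C$ be the maximal prosolvable extension of $\Q$. The field $k=\Q^{\mathrm{solv}}\cap\R$ is not real closed, since $x^5-x-1$ has no root in it, but $\SH^{C_2}$ embeds in $\SH_k$. Over the euclidean field of real constructible numbers the functor is faithful but not full.

Our second theorem says what remains of the correspondence over other fields. Let $k$ have characteristic zero and absolute Galois group $\Gamma$. Let $T\subset\Gamma$ be the set of elements of order two, with the conjugation action, and let $Z$ be the disjoint union of $T$ and the free orbit $\Gamma$. The simplicial profinite $\Gamma$-set $Z^{\bullet+1}$ is a model of the universal proper $\Gamma$-space. For a profinite $\Gamma$-set $Y$ with finite quotients $Y_j$, put $\SS_\Gamma^Y=\colim_j F(Y_{j+},\SS_\Gamma)$, and define
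\[
\widehat\SS_\Gamma=\Tot\,\SS_\Gamma^{Z^{\bullet+1}}.
\]
This commutative ring $\Gamma$-spectrum depends only on the profinite group $\Gamma$. Its homotopy groups are the equivariant stable cohomotopy groups of $Z^{\bullet+1}$. We show that $\pi^\Gamma_n\SS_\Gamma\to\pi^\Gamma_n\widehat\SS_\Gamma$ factors canonically through $\pi^k_n\SS_k$, and we prove the following.

\begin{theorem}[Theorem \ref{thm:range}]\label{thm:rangeintro}
Let $k$ be a field of characteristic zero with $\vcd(k)=d<\infty$. The map $\pi^k_n\SS_k\to\pi^\Gamma_n\widehat\SS_\Gamma$ is
\begin{enumerate}[(i)]
\item injective for $n=d-3$, and
\item bijective for $n\ge d-2$.
\end{enumerate}
For each $d\ge1$ there is such a field for which the conclusion fails with $d-1$ in place of $d$.
\end{theorem}

The fields treated in \cite{Levine,HO2} are those with $d=0$, and for them $\widehat\SS_\Gamma=\SS_\Gamma$. For number fields and $p$-adic fields the theorem covers every $n\ge0$.

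Let $\EE_k\subseteq\SH_k$ be the category of \emph{Artin motivic spectra}, the localizing subcategory generated by finite \'etale $k$-schemes. The Heller--Ormsby theorem says that $\EE_k\simeq\SH^{C_2}$ for real closed $k$. In this form it extends as follows.

\begin{corollary}[Corollary \ref{cor:artin}]
If $k$ has characteristic zero and $\vcd(k)\le3$, then $\EE_k$ is the category of modules over an explicit commutative ring in $\SH^\Gamma$ which depends only on $\Gamma$.
\end{corollary}

The embedding theorems of \cite{Levine,HO2} are inputs to our proofs, and the use of the slice tower follows \cite{Levine}. The closest recent work is that of Bachmann, Burklund and Xu \cite{BBX}. Their computation of completed motivic stems contains the $(\ell,\eta)$-completed form of (iii)$\Rightarrow$(i) when $L=k$. They prove Quillen--Lichtenbaum properties for spectra such as $\HH\Z$ and $\mathrm{MGL}$, and they reconstruct completed cellular motivic categories of fields of small cohomological dimension from the Galois group and its cyclotomic character. Like them, we handle orderings by means of Scheiderer's $b$-topology \cite{Scheiderer,ES}, here in the form of the cover $Z$. \'Etale descent for the Bott-inverted sphere is due to Bachmann, Elmanto and {\O}stv{\ae}r \cite{BEO}, who also mention a Quillen--Lichtenbaum statement for the sphere in connection with \cite{BBX}. Theorem \ref{thm:rangeintro} and its corollary involve no completion, no Bott element and no cyclotomic character.

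\subsection*{Outline}
Section \ref{sec:prelim} collects the results we quote. In Section \ref{sec:stems} we show that only the first $d$ slices of the sphere can fail to descend along $Z$, and we deduce Theorem \ref{thm:rangeintro} and its corollary. Section \ref{sec:solv} characterizes solvably closed fields of characteristic zero by their stable stems. The proof of Theorem \ref{thm:main} is completed in Section \ref{sec:proof}.

\subsection*{Notation}
\begin{itemize}
\item $\SH_k$ and $\SH^G$ are regarded as stable $\infty$-categories, with units $\SS_k$ and $\SS_G$. The words ``full'' and ``faithful'' refer to homotopy categories. The classical sphere is $\SS$, and $\map$ and $\End$ denote mapping spectra.
\item For $G$ profinite, $\SH^G$ is the colimit, in presentable $\infty$-categories, of the $\SH^{G/N}$ along inflation, with $N$ open and normal. The Burnside ring is $A(G)=\colim A(G/N)=\pi_0\End(\SS_G)$.
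\item $S^{m+n\alpha}=(S^1)^{\wedge m}\wedge\mathbb{G}_m^{\wedge n}$. We write $\pi^k_nX=[S^n,X]_k$ and $\pi^G_nX=[S^n,X]_G$, and $\ul\pi_n$ for homotopy Mackey functors.
\item $\one$ is the motivic sphere over $\Q$. For $X\in\SH_\Q$ and a field $F$ of characteristic zero, $X(F)=\map(\SS_F,X_F)$. Thus $\one(F)=\End(\SS_F)$.
\item $\vcd(k)$ is the cohomological dimension of $k[i]$, and $\Sper k$ is the profinite space of orderings of $k$.
\item $\Cont(Y,M)$ is the group of locally constant functions $Y\to M$. The letter $\ell$ denotes a prime. A spectrum is \emph{torsion} if its homotopy groups are.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}
The functor $c^*=c^*_{L/k}$ is symmetric monoidal, preserves colimits, and sends $G/U_+$ to $\spec(L^U)_+$ for $U$ open. It carries restriction of groups to base change of fields. See \cite[\S4]{HO1}, and \cite[\S\S9--10]{BH} for profinite groups. Write $c_*$ for its right adjoint.

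Mapping spectra between compact motivic spectra commute with filtered unions of base fields \cite[Appendix A]{Hoyois}. We refer to this as \emph{continuity}. In particular, for a closed subgroup $H\le G$, the map
\begin{equation}\label{eq:unit}
\End(\SS_H)\longrightarrow\End(\SS_{L^H})
\end{equation}
is the filtered colimit of the corresponding maps for the open subgroups containing $H$. The orbits $G/U_+$ are dualizable compact generators with compact images, so $c_*c^*Y\simeq c_*\SS_k\wedge Y$. Hence $c^*$ is full and faithful if and only if \eqref{eq:unit} is an equivalence for every open $H$.

\begin{theorem}[{\cite[Theorem 1]{Levine}, \cite[Theorem 1.1]{HO2}}]\label{thm:LHO}
If $K$ is real closed, or algebraically closed of characteristic zero, then $c^*_{K[i]/K}$ is full and faithful.
\end{theorem}

For the rest of this section $F$ is a field of characteristic zero. By Morel's theorems \cite{Morel}, $\one(F)$ is connective and $\pi_0\one(F)=GW(F)$. There is a splitting $\one[1/2]\simeq\one^+\vee\one^-$ in which $\one^+$ is the $\eta$-completion of $\one[1/2]$ and $\one^-=\one[1/2,\rho^{-1}]$; the same holds over $F$ \cite[\S2]{HO2}. The rationalization of $\one^+$ is $\HH\Q$ \cite[Theorems 11 and 16.2.13]{CD}. Bachmann \cite{Bachmann:rho} identifies $\SH_F[\rho^{-1}]$ with sheaves of spectra on $\Sper F$. Therefore, naturally in $F$,
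\begin{equation}\label{eq:pm}
\pi_*\one^+(F)\otimes\Q=\Q\ \text{ in degree }0,\qquad
\pi_n\one^-(F)=\Cont(\Sper F,\pi_n\SS[1/2]).
\end{equation}

For an abelian group $A$ and $q\ge0$, put $\MM(A,q)=\Sigma^{-q+q\alpha}\HH A$. This represents motivic cohomology in weight $q$. If $A$ is finite of exponent $m$, put $A(q)=A\otimes\mu_m^{\otimes q}$. The norm residue theorem \cite{Voevodsky}, in its Beilinson--Lichtenbaum form, says that the map to \'etale cohomology gives
\begin{equation}\label{eq:BL}
\pi_{-a}\MM(A,q)(F)\cong
\begin{cases}H^a(F,A(q))&a\le q,\\0&a>q.\end{cases}
\end{equation}
The spectrum $\HH\Z(F)$ is $\Z$ in degree zero.

Let $f_q\one$ and $s_q\one$ be the effective covers and the slices of $\one$, and put $\one_{<q}=\one/f_q\one$. These commute with base change to $F$ \cite[\S4]{Hoyois}. Write $E^{s,q}=\Ext^{s,2q}_{MU_*MU}(MU_*,MU_*)$.

\begin{theorem}[{\cite[\S8]{Levine}, \cite[Theorems 2.12 and 3.50]{RSO}}]\label{thm:slices}
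There are equivalences $s_0\one\simeq\HH\Z$ and
\[
s_q\one\simeq\bigvee_{s}\Sigma^{2q-s}\MM(E^{s,q},q).
\]
Over $F$, the homotopy limit of the tower $\{\one_{<q}\}$ is the $\eta$-completion of $\SS_F$.
\end{theorem}

We need a few standard facts about the groups $E^{s,q}$ for $q\ge1$ \cite[Chapters 4 and 5]{Ravenel}. They are finite, they vanish unless $1\le s\le q$, and $E^{1,q}\ne0$. The $\ell$-primary part of $E^{s,q}$ vanishes unless $q=j(\ell-1)$ with $s\le j$. The $\ell$-primary part of $E^{1,\ell-1}$ is $\Z/\ell$.

Put $X_2=\one/2$, and $X_\ell=\one^+/\ell$ for odd $\ell$.

\begin{lemma}\label{lem:conv}
If $\ell$ is odd or $\vcd(F)<\infty$, then $X_\ell(F)\simeq\holim_q(\one_{<q}/\ell)(F)$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:slices} the limit is $\map(\SS_F,(\SS_F/\ell)^\wedge_\eta)$. For odd $\ell$, the $\eta$-completion is the plus part. For $\ell=2$ we use \cite[Theorem 1]{HKO}: if $\mathrm{cd}_2(F[i])<\infty$, then $(\SS_F)^\wedge_2\to(\SS_F)^\wedge_{2,\eta}$ is an isomorphism on homotopy groups.
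\end{proof}

Finally, if $a>\vcd(F)$, then restriction to the real closures gives an isomorphism
\begin{equation}\label{eq:real}
H^a(F,\Z/2)\cong\Cont(\Sper F,\Z/2);
\end{equation}
see \cite[\S7]{Scheiderer}.

\section{Stable stems and Galois cohomotopy}\label{sec:stems}
In this section $k$ has characteristic zero, $\Gamma=\Gal(\bar k/k)$, $c^*=c^*_{\bar k/k}$, and $\vcd(k)\le d<\infty$.

By Artin--Schreier theory, the nontrivial finite subgroups of $\Gamma$ are the groups $\{1,t\}$ with $t\in T$, and their fixed fields are the real closures of $k$. The centralizer of $t$ is $\{1,t\}$. The set $T$ is closed, since it consists of the solutions of $t^2=1$ outside $\Gal(\bar k/k[i])$, and $T/\Gamma\cong\Sper k$. The only property of $Z$ that we use is that it is the disjoint union of $T$ and a nonempty free profinite $\Gamma$-set. This property and the bound on $\vcd$ pass to open subgroups of $\Gamma$.

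By a \emph{presheaf} we mean a presheaf of spectra on finite continuous $\Gamma$-sets which takes finite disjoint unions to products. We extend a presheaf $P$ to profinite $\Gamma$-sets by $P(\lim Y_j)=\colim P(Y_j)$. Its failure to descend along $Z$ is measured by
\[
DP=\cof\big(P(*)\to\Tot P(Z^{\bullet+1})\big).
\]
The functor $D$ is exact. A $\Gamma$-spectrum $N$ gives the presheaf $Y\mapsto\map(Y_+,N)$. For $X\in\SH_\Q$ we also write $X$ for the presheaf given by $c_*X_k$. By continuity, $X(\Gamma/H)=X(\bar k^H)$ for every closed subgroup $H$.

\begin{lemma}\label{lem:stalk}
Let $P$ be a presheaf and $Y$ a profinite $\Gamma$-set. Then $\pi_nP(Y)$ is naturally the group of global sections of a sheaf on $Y/\Gamma$ whose stalk at the orbit of $y$ is $\pi_nP(\Gamma/\Gamma_y)$. If these stalks vanish for all $n$ outside a closed $\Gamma$-subset $Y'$, then $P(Y)\simeq P(Y')$.
\end{lemma}
\begin{proof}
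On clopen $\Gamma$-subsets $V\subseteq Y$, the functor $V\mapsto\pi_nP(V)$ takes finite disjoint unions to products. It therefore defines a sheaf on the profinite space $Y/\Gamma$. For any closed $\Gamma$-subset $Y'$ we have $P(Y')=\colim_{V\supseteq Y'}P(V)$. Taking $Y'$ to be an orbit identifies the stalks. Under the last hypothesis, $P(Y\smallsetminus V)=0$ for all $V\supseteq Y'$, which proves the last claim.
\end{proof}

For a $\Gamma$-spectrum $N$, put $\widehat N=\Tot(N\wedge\SS_\Gamma^{Z^{\bullet+1}})$. For $U$ open we then have $\widehat N(\Gamma/U)=\Tot N(\Gamma/U\times Z^{\bullet+1})$. Let $R=c_*\SS_k$. By Theorem \ref{thm:LHO}, the unit $\SS_\Gamma\to R$ is an equivalence on $\Gamma/H$ whenever $H$ is finite. All stabilizers in $\Gamma/U\times Z^{m+1}$ are finite, so Lemma \ref{lem:stalk} gives $\widehat\SS_\Gamma\simeq\widehat R$. We obtain a map of commutative rings
\[
\phi:R\longrightarrow\widehat R\simeq\widehat\SS_\Gamma.
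\]
It induces the map of Theorem \ref{thm:rangeintro}, and the $\Gamma$-fixed points of its cofiber are $D\one$. If $d=0$, then $Z$ has a fixed point, so $\widehat N=N$ and $\phi$ is an equivalence. Until Theorem \ref{thm:range} we assume that $d\ge1$.

\begin{lemma}\label{lem:support}
If $P(\Gamma)=0$, then $DP\simeq\cof(P(*)\to P(T))$. In particular $D\one^-=0$.
\end{lemma}
\begin{proof}
The points of $Z^{m+1}$ with nontrivial stabilizer are the points $(t,\dots,t)$ with $t\in T$. By Lemma \ref{lem:stalk}, restriction to this diagonal identifies $P(Z^{\bullet+1})$ with the constant cosimplicial spectrum $P(T)$.

By \eqref{eq:pm} we have $\one^-(\Gamma)=0$, and the sheaf on $T/\Gamma=\Sper k$ associated to $\pi_n\one^-$ is constant with value $\pi_n\SS[1/2]$. The same formula then says that $\one^-(*)\to\one^-(T)$ is an equivalence.
\end{proof}

For a discrete $\Gamma$-module $M$, let $P_M(Y)$ be the spectrum associated to the complex of continuous cochains of $\Gamma$ with values in $\Cont(Y,M)$. By \eqref{eq:BL}, the presheaf $\MM(A,q)$ is the objectwise truncation $\tau_{\ge-q}P_{A(q)}$ when $A$ is finite. The presheaf $\HH\Z$ is $\tau_{\ge0}P_\Z$. For $q\ge0$ put $D_q(M)=D(\tau_{\ge-q}P_M)$, and write
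\[
r^a:H^a(\Gamma,M)\longrightarrow H^a(\Gamma,\Cont(T,M))
\]
for the natural map.

\begin{lemma}\label{lem:trunc}
The spectrum $D_q(M)$ is torsion and concentrated in degrees at most $-q-1$, and $\pi_{-q-1}D_q(M)=\ker r^{q+1}$. If $M=\mu_\ell^{\otimes j}$, then $\pi_{-a}D_q(M)=0$ for $a>d+1$, and $D_q(M)=0$ for $q\ge d$.
\end{lemma}
\begin{proof}
Since $Z$ is nonempty, $\Cont(Z^{\bullet+1},M)$ is a resolution of $M$ by discrete $\Gamma$-modules. The resulting first quadrant double complex of cochains shows that $DP_M=0$. Hence $D_q(M)\simeq\Sigma^{-1}D(\tau_{<-q}P_M)$. The spectrum $P_M(\Gamma)$ is $M$ in degree zero, so Lemma \ref{lem:support} applies to $\tau_{<-q}P_M$ and gives
\[
D_q(M)\simeq\fib\big(\tau_{<-q}P_M(*)\to\tau_{<-q}P_M(T)\big).
\]
On homotopy groups this map consists of the $r^a$ with $a>q$. Galois cohomology is torsion in positive degrees, so the first sentence follows.

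For the second it suffices to see that $r^a$ is bijective for $a>d$. If $\ell$ is odd, its source and target vanish because $\mathrm{cd}_\ell(\Gamma)\le d$. If $\ell=2$, its target is $\Cont(\Sper k,\Z/2)$ by Lemma \ref{lem:stalk}, and we use \eqref{eq:real}.
\end{proof}

The next lemma needs some care because totalization does not in general commute with rationalization.

\begin{lemma}\label{lem:torsion}
The spectrum $D\one$ is torsion.
\end{lemma}
\begin{proof}
Let $B$ be the presheaf $Y\mapsto\prod_{Y/\Gamma}\SS$, and let $B'$ be the cofiber of the unit map $B\to\one$. By Levine's theorem $B'(\Gamma)=0$, so $DB'\simeq\cof(B'(*)\to B'(T))$. By \eqref{eq:pm}, the map $B\to\one^+$ is a rational equivalence, so $B'$ and $\one^-$ have the same rationalization. Since $\one^-(*)\simeq\one^-(T)$, the spectrum $DB'$ is torsion.

It remains to treat $B$. For an abelian group $A$ with trivial action, let $h^a(A)$ be the cohomology of the complex $\Cont(Z^{\bullet+1}/\Gamma,A)$. This complex is $(\tau_{\ge0}P_A)(Z^{\bullet+1})$, and it is exact in $A$. By Lemma \ref{lem:trunc}, $h^0(A)=A$, and $h^a(A)=\pi_{-a}D_0(A)$ is torsion for $a>0$. Moreover $h^a(\Z/\ell)=0$ for $a>d+1$. For $a>d+2$, every prime therefore acts injectively on the torsion group $h^a(\Z)$, which must vanish. So $h^a(A)=0$ for $a>d+2$ and all finitely generated $A$. The Bousfield--Kan spectral sequence
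\[
h^a(\pi_n\SS)\Longrightarrow\pi_{n-a}\Tot B(Z^{\bullet+1})
\]
thus has finitely many nonzero lines and converges strongly. The groups $\pi_nB(*)$ map isomorphically onto the line $a=0$, and the other lines are torsion. Hence $DB$ is torsion.
\end{proof}

\begin{proposition}\label{prop:finite}
The map $D\one\to D\one_{<d}$ is an equivalence.
\end{proposition}
\begin{proof}
Both sides are torsion, by Lemmas \ref{lem:trunc} and \ref{lem:torsion} and Theorem \ref{thm:slices}. It is therefore enough to work modulo each prime $\ell$. We have $D(\one/\ell)\simeq DX_\ell$ by Lemma \ref{lem:support}. For $q\ge d$, the slice $s_q\one$ is a finite extension of suspensions of spectra $\MM(\Z/p,q)$ with $p$ prime, so $Ds_q\one=0$ by Lemma \ref{lem:trunc}. Thus the tower $D(\one_{<q}/\ell)$ is constant from $q=d$ on. Put
\[
W_q=\fib(X_\ell\to\one_{<q}/\ell)\in\SH_\Q.
\]
We must show that $\holim_qDW_q=0$. Lemma \ref{lem:conv} gives $\holim_qW_q(k)=0$. Since $\Tot$ commutes with limits, it suffices to prove that $\holim_qW_q(Z^{m+1})=0$ for every $m\ge0$.

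Let $K$ be real closed, or algebraically closed of characteristic zero, and let $K_0$ be its subfield of algebraic numbers. By Theorem \ref{thm:LHO}, $X_\ell(K_0)\to X_\ell(K)$ is an equivalence of spectra with finite homotopy groups. (The stems $\pi^{C_2}_n\SS_{C_2}$ are finitely generated by the tom Dieck splitting.) The same holds for $\one_{<q}/\ell$, by Theorem \ref{thm:slices} and \eqref{eq:BL}, and hence for $W_q$.

Lemma \ref{lem:conv} and the Milnor sequence give $\lim_q\pi_nW_q(K_0)=0$. A tower of finite groups with zero limit is pro-zero. There are only two fields $K_0$ up to isomorphism. So for each $n$ and $q$ there is a single $q'\ge q$ such that $\pi_nW_{q'}(K)\to\pi_nW_q(K)$ is zero for all $K$ as above. By Lemma \ref{lem:stalk}, the map $\pi_nW_{q'}(Z^{m+1})\to\pi_nW_q(Z^{m+1})$ is zero too. This gives the required vanishing.
\end{proof}

Theorem \ref{thm:rangeintro} follows from the next statement and the long exact sequence of $\phi$.

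\begin{theorem}\label{thm:range}
Let $k$ have characteristic zero and $\vcd(k)\le d<\infty$. Then the cofiber $Q$ of $\phi:c_*\SS_k\to\widehat\SS_\Gamma$ satisfies $\ul\pi_nQ=0$ for $n\ge d-2$. If $d\ge1$ and $k=\C((t_1))\cdots((t_d))$, then $\pi^\Gamma_{d-3}Q\ne0$.
\end{theorem}
\begin{proof}
We may assume that $d\ge1$. As our hypotheses pass to open subgroups, it suffices to study $Q^\Gamma=D\one\simeq D\one_{<d}$. Since $H^1(\Gamma,\Z)=0$, Lemma \ref{lem:trunc} shows that $Ds_0\one=D_0(\Z)$ lies in degrees at most $-2\le d-3$. For $1\le q\le d-1$ we have
\[
Ds_q\one\simeq\bigvee_{s=1}^q\Sigma^{2q-s}D_q\big(E^{s,q}(q)\big).
\]
The summand indexed by $s$ lies in degrees at most $q-s-1\le d-3$. This proves the vanishing.

For $k=\C((t_1))\cdots((t_d))$ we have $\Gamma\cong\widehat\Z^d$ and $T=\emptyset$, and all Tate twists are trivial. If $d\ge2$, only the summand with $(q,s)=(d-1,1)$ reaches degree $d-3$. Hence
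\[
\pi_{d-3}D\one\cong H^d(\widehat\Z^d,E^{1,d-1})\cong E^{1,d-1}\ne0.
\]
If $d=1$, then $\pi_{-2}D\one=H^2(\widehat\Z,\Z)=\Q/\Z$.
\end{proof}

\begin{remark}
Let $X$ and $Y$ be finite $\Gamma$-CW spectra. Suppose that the cells of $X$ have dimension at least $a$, that those of $Y$ have dimension at most $b$, and that $a-b\ge d-2$. Since orbits are self-dual, the theorem gives $[c^*X,c^*Y]_k\cong[X,\widehat\SS_\Gamma\wedge Y]_\Gamma$.
\end{remark}

Let $\ul I$ be the image of the Burnside functor $\ul\pi_0\SS_\Gamma$ in $\ul\pi_0\widehat\SS_\Gamma$. Form the pullback of commutative ring $\Gamma$-spectra
\[
\SS'_\Gamma=\tau_{\ge0}\widehat\SS_\Gamma\times_{\HH\ul\pi_0\widehat\SS_\Gamma}\HH\ul I.
\]
This ring depends only on $\Gamma$, and it is $\SS_\Gamma$ when $\Gamma$ is finite.

\begin{corollary}\label{cor:artin}
If $k$ has characteristic zero and $\vcd(k)\le3$, then $c^*$ induces a symmetric monoidal equivalence $\mathrm{Mod}_{\SS'_\Gamma}(\SH^\Gamma)\simeq\EE_k$.
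\end{corollary}
\begin{proof}
The functor $c^*$ takes dualizable compact generators of $\SH^\Gamma$ to compact generators of $\EE_k$. Hence $\EE_k\simeq\mathrm{Mod}_R(\SH^\Gamma)$ by \cite[Proposition 5.29]{MNN}. The ring $R$ is connective, so $\phi$ lifts to $\tau_{\ge0}\widehat\SS_\Gamma$. By Theorem \ref{thm:range}, the lift is injective on $\ul\pi_0$ and bijective on $\ul\pi_n$ for $n\ge1$.

It remains to show that $\ul\pi_0\SS_\Gamma\to\ul\pi_0R$ is surjective. Over a finite extension $F$ of $k$ this is the Dress map, which sends a finite \'etale $F$-algebra to its trace form \cite[\S3]{HO1}. The algebra $F[x]/(x^2-a)$ has trace form $\langle2\rangle+\langle2a\rangle$. Taking $a=2$ shows that $\langle2\rangle$ is in the image. So every $\langle2a\rangle$ is in the image, and these generate $GW(F)$.
\end{proof}

\begin{remark}
The proof constructs a map $R\to\SS'_\Gamma$ in any dimension. By the last part of Theorem \ref{thm:range}, it is not an equivalence for $\C((t_1))\cdots((t_d))$ when $d\ge4$. We do not know whether $\EE_k$ is determined by $\Gamma$ in some other way when $\vcd(k)\ge4$.
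\end{remark}

\section{Solvably closed fields}\label{sec:solv}
We now compare stable stems in all degrees, beginning with the positive statement.

\begin{proposition}\label{prop:suff}
Suppose that $k$ has characteristic zero and that $L=k[i]$ is solvably closed. Let $G=\Gal(L/k)$. Then $\End(\SS_G)\to\End(\SS_k)$ is an equivalence.
\end{proposition}
\begin{proof}
The field $k$ is the filtered union of its subfields $k'$ which have finite transcendence degree over $\Q$ and are algebraically closed in $k$. For such $k'$ we have $\Gal(k'[i]/k')=G$, and $k'[i]$ is algebraically closed in $L$. The absolute Galois group of $k'[i]$ is then a quotient of that of $L$, so $k'[i]$ is solvably closed. By continuity we may replace $k$ by $k'$, and so assume that $\vcd(k)<\infty$.

If $L=k$, then $k$ has no ordering, and we put $K=\bar k$. Suppose that $L\ne k$. Every element of $L$ is a square. Taking norms shows that sums of squares in $k$ are squares, and writing $a=(x+iy)^2$ shows that every $a\in k$ is a square or the negative of one. Since $-1$ is not a square, $k$ has a unique ordering. Let $K$ be its real closure. In both cases $\Gal(\bar k/K)\cong G$ and $\Sper K\cong\Sper k$. By Theorem \ref{thm:LHO}, it suffices to show that $\one(k)\to\one(K)$ is an equivalence.

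By \eqref{eq:pm}, this map is a rational equivalence and $\one^-(k)\simeq\one^-(K)$. It remains to show that $X_\ell(k)\simeq X_\ell(K)$ for every $\ell$. The field $L$ contains all roots of unity, and $L^\times/\ell=0$ by Kummer theory. The norm residue theorem gives $H^a(L,\mu_\ell^{\otimes q})=0$ for $a>0$. Hence
\[
H^*(k,\mu_\ell^{\otimes q})\cong H^*(G,\mu_\ell^{\otimes q})\cong H^*(K,\mu_\ell^{\otimes q}).
\]
By \eqref{eq:BL} and Theorem \ref{thm:slices}, $(\one_{<q}/\ell)(k)\to(\one_{<q}/\ell)(K)$ is an equivalence for every $q$. Now apply Lemma \ref{lem:conv}.
\end{proof}

The obstruction in positive characteristic is due to Bachmann. (The $p$-complete stems in characteristic $p$ have since been computed by Bachmann and Hopkins \cite{BHop}.)

\begin{lemma}\label{lem:charp}
If $F$ has characteristic $p>0$, then $\pi_*\SS\to\pi^F_*\SS_F$ is not injective.
\end{lemma}
\begin{proof}
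By base change we may take $F=\mathbb{F}_p$. The main theorem of \cite{Bachmann:strict} makes the connective spectrum $\End(\SS_F)_{(p)}$ a module over the classical Eilenberg--Mac Lane spectrum of $\Z$. Every map to it from $\SS$ therefore factors through that spectrum. So the $p$-primary torsion of $\pi_*\SS$, which is nonzero, maps to zero.
\end{proof}

Cyclic extensions of odd prime degree $\ell$ are invisible in $GW$. We detect them by multiples of $\alpha_1$ in degree $2\ell-4$.

\begin{proposition}\label{prop:nec}
If $\SS\to\End(\SS_F)$ is an equivalence, then $F$ has characteristic zero and is solvably closed.
\end{proposition}
\begin{proof}
The characteristic is zero by Lemma \ref{lem:charp}. We must show that $H^1(F,\Z/\ell)=0$ for every $\ell$. Since $GW(F)=\Z$, every element of $F$ is a square. This settles $\ell=2$.

Let $\ell$ be odd, and put $\Phi(X)=\fib(X(F)\to X(\bar F))$ for $X\in\SH_\Q$. The hypothesis and Levine's theorem give $\Phi(\one)=0$. Since $X_\ell$ is a summand of $\one/\ell$, Lemma \ref{lem:conv} gives
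\begin{equation}\label{eq:vanish}
\holim_q\Phi(\one_{<q}/\ell)=0.
\end{equation}
The layers of this tower are the spectra $\Phi(s_q\one/\ell)$. They vanish unless $q=j(\ell-1)$ with $j\ge1$. For such $q$ the Galois module $\mu_\ell^{\otimes q}$ is trivial. By \eqref{eq:BL}, $\pi_{-a}\Phi(\MM(\Z/\ell,q))$ is then $H^a(F,\Z/\ell)$ for $1\le a\le q$, and zero otherwise.

Only the summands with $s\le j$ in Theorem \ref{thm:slices} contribute to $s_q\one/\ell$. So $\Phi(s_q\one/\ell)$ lies in degrees at least $q-j=j(\ell-2)$. These bounds tend to infinity, and they are at least $2\ell-4$ for $j\ge2$. The fiber of the map from the limit in \eqref{eq:vanish} to
\[
\Phi(\one_{<\ell}/\ell)\simeq\Phi(s_{\ell-1}\one/\ell)
\]
therefore lies in degrees at least $2\ell-4$. Hence this map is surjective on $\pi_{2\ell-4}$, and $\pi_{2\ell-4}\Phi(s_{\ell-1}\one/\ell)=0$. But $\Sigma^{2\ell-3}\MM(\Z/\ell,\ell-1)$ is a summand of $s_{\ell-1}\one/\ell$, and it contributes $H^1(F,\Z/\ell)$ to this group.
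\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
It remains to bound the Galois group. For finite extensions the following lemma is due to Rojas-Echenique \cite{Rojas}. We include a proof that covers infinite ones.

\begin{lemma}\label{lem:dress}
Let $L/k$ be a Galois extension in characteristic zero with group $G$. If $A(G)\to GW(k)$ is injective, then $L=k$, or $L=k[\sqrt a]$ with $a$ not a sum of squares in $k$.
\end{lemma}
\begin{proof}
Suppose that the conclusion fails. Then either $|G|>2$, or $L$ is quadratic and lies in every real closure of $k$. In either case $G$ has a nontrivial finite quotient $\bar G$ in which $\Gal(\bar k/K)$ has proper image for every real closure $K\subset\bar k$.

The mark homomorphism of $A(\bar G)$ is injective and rationally bijective. So there is a nonzero $x\in A(\bar G)$ which restricts to zero on every proper subgroup. By base change, its image in $GW(k)$ has rank zero and all signatures zero. This image is torsion by Pfister's local-global principle. Since $A(\bar G)$ is torsion free and embeds in $A(G)$, the map is not injective.
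\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (iii). Proposition \ref{prop:suff}, applied to $L/k$ and to $L/L$, shows that \eqref{eq:unit} is an equivalence for every subgroup of $G$. This gives (i), and (i) clearly implies (ii).

Assume (ii). Let $H\le G$ be closed, and let $x\in\pi_n\End(\SS_H)$ be in the kernel of \eqref{eq:unit}. We claim that
\begin{equation}\label{eq:kill}
gx=0\quad\text{for some $g\in A(H)$ of virtual cardinality $1$.}
\end{equation}
By continuity, $x$ is the restriction of a map $f:\Sigma^nG/U_+\to\SS_G$ with $c^*f=0$, for some open $U\supseteq H$. Let $u:\SS_G\to C$ be the cofiber of $f$. Then $c^*u$ has a retraction. By fullness it has the form $c^*v$ for some $v:C\to\SS_G$. The element $vu\in A(G)$ satisfies $vuf=0$ and $c^*(vu)=1$. After base change to $L$, the element $c^*(vu)$ acts on $\HH\Z$ by the virtual cardinality of $vu$, which is therefore $1$. Restricting $vu$ to $H$ proves \eqref{eq:kill}.

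Take $H$ trivial. Then \eqref{eq:kill} says that $\pi_*\SS\to\pi^L_*\SS_L$ is injective. This map is also a filtered colimit of surjections, by fullness. Proposition \ref{prop:nec} shows that $L$ is solvably closed of characteristic zero.

Next take $H$ to be a pro-$\ell$ Sylow subgroup of $G$. An element of $A(H)$ of virtual cardinality $1$ has all its marks congruent to $1$ modulo $\ell$, so it is not a zero divisor. By \eqref{eq:kill}, the map $A(H)\to GW(L^H)$ is injective, and Lemma \ref{lem:dress} gives $|H|\le2$. As this holds for every $\ell$, we have $|G|\le2$. Note that $i\in L$, because $L$ is solvably closed. If $G$ is trivial, it follows that $L=k=k[i]$. If $|G|=2$, the same lemma with $H=G$ shows that $k$ is formally real, and again $L=k[i]$. This proves (iii).

Finally, suppose that $c^*_{L/k}$ is faithful. Inflation $\pi_*\SS\to\pi^G_*\SS_G$ is split injective, so $\pi_*\SS\to\pi^k_*\SS_k$ is injective. The characteristic is zero by Lemma \ref{lem:charp}, and $L$ has the stated form by Lemma \ref{lem:dress}. Conversely, suppose that $L/k$ has this form. If $L=k$, put $K=\bar k$. Otherwise let $K$ be a real closure of $k$ in which $a$ is negative. Then $\Gal(\bar k/K)\cong G$, and the composite of $c^*_{L/k}$ with base change to $K$ is $c^*_{\bar k/K}$. The composite is faithful by Theorem \ref{thm:LHO}, and hence so is $c^*_{L/k}$.
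\end{proof}

\end{document}
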